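# Fourier decay for Patterson–Sullivan measures beyond convex cocompactness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Patterson–Sullivan measures of all finitely generated, Zariski dense Kleinian groups have polynomial Fourier decay. For geometrically infinite groups the rate is universal: every exponent below $2/9$ is admissible, and every exponent below $1/3$ in bounded geometry. In all dimensions we give a criterion for the decay of conformal measures of an arbitrary discrete group. It covers geometrically finite groups and normal subgroups of convex cocompact groups, and so contains the theorem of Baker, Khalil and Sahlsten on the convex cocompact case. An example shows that finite generation cannot be dropped from the first result.

## 1. Introduction

### 1.1. Background and summary of main results

Let $\Gamma$ be a discrete group of orientation preserving isometries of $\mathbb H^{d+1}$, with limit set $\Lambda\subset\mathbb S^d$ and critical exponent $\delta$. A probability measure $\mu$ on $\mathbb S^d$ is *$s$-conformal* if
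$$\mu(\gamma E)=\int_E|\gamma'|^s\,d\mu$$
for all $\gamma\in\Gamma$ and all Borel sets $E$. We study the following property of such measures.

**Definition 1.1.** The measure $\mu$ has *Fourier decay with exponent $\kappa$* if, for every $A\ge1$, there is $C$ such that
$$\Big|\int e^{i\lambda\varphi}\psi\,d\mu\Big|\le C\lambda^{-\kappa}\qquad(\lambda\ge1)\tag{1.1}$$
whenever $\varphi$ is real, $\|\varphi\|_{C^2}+\|\psi\|_{C^1}\le A$, and $|\nabla\varphi|\ge1/A$ on $\operatorname{supp}\psi\cap\operatorname{supp}\mu$. It has *polynomial Fourier decay* if this holds for some $\kappa>0$.

Polynomial decay of the Patterson–Sullivan measure was established by Bourgain and Dyatlov [BD] for convex cocompact Fuchsian groups, and by Li, Naud and Pan [LNP] for Zariski dense Kleinian Schottky groups. Baker, Khalil and Sahlsten [BKS, Theorem 1.9] proved it for all Zariski dense convex cocompact groups, and remarked that their proof can be adapted to geometrically finite groups. Fuchsian groups with cusps are treated in [LPS]. Lequen and Sahlsten [LS] found an explicit exponent for Fuchsian Schottky groups with $\delta>1/2$.

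In all these cases, typical geodesics return to a compact set. This fails for a finitely generated, geometrically infinite Kleinian group with $\Lambda\neq\mathbb S^2$. Its Patterson–Sullivan measures are singular, and almost every geodesic ray escapes to infinity. We know of no earlier decay result for these measures. We prove:

1. Polynomial decay for **all finitely generated Zariski dense Kleinian groups**, with a universal exponent in the geometrically infinite case: Theorem 1.2.
2. A criterion for **conformal measures of arbitrary discrete groups**, in every dimension: Theorem 1.5 and Corollary 1.6.
3. Failure of decay for an **infinitely generated group** of divergence type: Theorem 1.7.

### 1.2. Discussion of the method

The strategy of [BKS] consists of averaging, flattening and separation. We carry out the averaging by integrating over all frames, which requires no assumption on $\Gamma$.

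For geometrically infinite groups, potential theory replaces flattening. The measure is the boundary value of a positive harmonic function $h$ on $\Gamma\backslash\mathbb H^3$, and oscillatory integrals see only $\nabla h$. We show that $h^{p/2}$ has finite energy on the convex core for every $0<p<1$. This allows us to apply Cauchy–Schwarz although the volume is infinite. The growth of $h$ was studied in bounded geometry by Sullivan [Su3] and by Bishop and Jones [BJ]. Most of our work concerns cusps and short geodesics.

The accompanying $L^2$ estimate is in the spirit of Kaufman [Ka] and of [LS]. Its exponent $1/3$ is the analogue of the bounds of Good [Go] and Bernstein–Reznikov [BR] for coefficients of automorphic forms.

For the general criterion we follow [BKS], including their idea of separating frequencies by their lengths. We need a finite-scale form of Khalil's flattening theorem [Kh] that allows exceptional scales. We prove it by a Dolgopyat-type induction modelled on [DJ, BLT].

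### 1.3. Finitely generated Kleinian groups

A parabolic fixed point $\xi$ is *bounded* if its stabiliser acts cocompactly on $\Lambda\setminus\{\xi\}$. By a *Patterson–Sullivan measure* we mean any $\delta$-conformal measure on $\Lambda$ with no atom at a bounded parabolic point. We do not assume that it is unique or ergodic.

**Theorem 1.2.** *Let $\Gamma<\mathrm{Isom}^+(\mathbb H^3)$ be discrete, finitely generated and Zariski dense, and let $\mu$ be a Patterson–Sullivan measure.*

1. *The measure $\mu$ has polynomial Fourier decay.*
2. *If $\Gamma$ is geometrically infinite, then $\mu$ has Fourier decay with every exponent $\kappa<2/9$.*
3. *If, in addition, $\Gamma\backslash\mathbb H^3$ is a manifold with injectivity radius bounded below, then every $\kappa<1/3$ is admissible.*

Zariski density refers to the real group $\mathrm{SO}(3,1)$. By (2), the limit set of every finitely generated, geometrically infinite Kleinian group has Fourier dimension at least $4/9$.

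**Remark 1.3.** Zariski density is necessary, since otherwise $\Lambda$ lies in a circle. The condition on atoms is also necessary, and the measures given by Patterson's construction satisfy it.

This last fact follows from Sullivan's argument [Su4], which does not use geometric finiteness. Place the bounded parabolic point at $\infty$ and let $P$ be its stabiliser. Every point of an orbit $\Gamma o$ has the form $p\gamma o$, with $p\in P$ and $\gamma o$ in a fixed Euclidean bounded set. Then $d(o,p\gamma o)=d(o,po)+d(o,\gamma o)+O(1)$. So the mass of Patterson's approximations near $\infty$ is bounded by a constant times a tail of the convergent series $\sum_{p\in P}e^{-(\delta-\varepsilon)d(o,po)}$.

### 1.4. General discrete groups

Let $o$ be the centre of the ball model. Write $x_t$ for the point at distance $t$ along the ray from $o$ to $x\in\mathbb S^d$.

**Definition 1.4.** For $R\ge1$, let $X_R$ be the set of $z\in\mathbb H^{d+1}$ with the following property. For all $x,x'\in\mathbb S^d$ and every $(d-1)$-sphere $\Sigma\subset\mathbb S^d$, there is $\gamma\in\Gamma$ with
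$$d(z,\gamma z)\le R,\qquad \angle_z\big(\gamma x,\Sigma\cup\{x'\}\big)\ge1/R .$$
Let $E(R,\theta,T)$ be the set of $x$ for which $\{t\in[0,T]:x_t\notin X_R\}$ has length greater than $\theta T$.

Thus $X_R$ consists of the points at which loops of length at most $R$ witness Zariski density. Its image in the quotient need not be compact.

**Theorem 1.5.** *Let $\Gamma<\mathrm{Isom}^+(\mathbb H^{d+1})$ be discrete and let $\mu$ be $s$-conformal, $s>0$.*

1. *Suppose that for every $\theta>0$ there are $R,c>0$ with $\mu(E(R,\theta,T))=O(e^{-cT})$. Then $\mu$ has polynomial Fourier decay.*
2. *Suppose that for every $\theta>0$ there is $R$ with $\mu(E(R,\theta,T))\to0$ as $T\to\infty$. Then the integral in (1.1) tends to $0$ as $\lambda\to\infty$, uniformly for fixed $A$.*

**Corollary 1.6.** *In every dimension, the following measures have polynomial Fourier decay:*

1. *the Patterson–Sullivan measure of a Zariski dense geometrically finite group;*
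2. *every conformal measure, of any dimension $s$, on the limit set of an infinite normal subgroup of a Zariski dense convex cocompact group.*

*If $\Gamma$ is Zariski dense and has finite Bowen–Margulis–Sullivan measure, then its Patterson–Sullivan measure satisfies the conclusion of Theorem 1.5(2).*

Some hypothesis on the group is needed.

**Theorem 1.7.** *For every $d\ge1$ there is an infinitely generated, Zariski dense discrete group of divergence type whose Patterson–Sullivan measure $\mu$ is unique and non-atomic, and has the following property. For every real Lipschitz function $\varphi$ there are $\lambda_k\to\infty$ with $e^{i\lambda_k\varphi}\to1$ in $\mu$-measure.*

### 1.5. Generalizations and future directions

We do not claim that the exponents in Theorem 1.2 are optimal. The loss from $1/3$ to $2/9$ comes from the thin part and may be avoidable. We also do not know whether Theorem 1.2(1) holds for $d\ge3$, where no tameness theorem is available.

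### 1.6. Organisation of the article

Section 2 contains the averaging formula. Section 3 proves parts (2) and (3) of Theorem 1.2. Section 4, which is independent of Section 3, proves Theorem 1.5 and Corollary 1.6. Theorem 1.2(1) follows from Theorem 1.2(2) and Corollary 1.6(1). Section 5 proves Theorem 1.7, and Appendix A proves the flattening estimate.

## 2. Preliminaries

We write $a\ll b$ or $a=O(b)$ for $|a|\le Cb$, and $a\asymp b$ for $a\ll b\ll a$. Constants may depend on $\Gamma$, $\mu$, $A$ and parameters already fixed. They never depend on $\lambda$ or on the frame $g$ defined below. We may assume that $\lambda$ is large.

### 2.1. Conformal measures and frames

Let $\mu$ be $s$-conformal. In the ball model, put
$$h(z)=\int\Big(\frac{1-|z|^2}{|x-z|^2}\Big)^s d\mu(x).$$
This function is positive and $\Gamma$-invariant, and it is harmonic if $s=d$. Differentiating under the integral gives, in the hyperbolic metric,
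$$|\nabla h|\le sh,\qquad|\nabla^2h|\ll h.\tag{2.1}$$

Let $\mathbb U=\mathbb R^d\times(0,\infty)$ be the upper half-space. A *frame* is an orientation preserving isometry $g:\mathbb U\to\mathbb H^{d+1}$. The set $\mathcal G$ of frames carries a bi-invariant Haar measure $dg$. We normalise it so that the maps $g\mapsto gz$ and $g\mapsto g^{-1}o$ send it to hyperbolic volume. If $g^{-1}o=(b,u)$, then
$$|g'(y)|=\frac{2u}{u^2+|y-b|^2}\qquad(y\in\mathbb R^d).$$

Define a measure on $\mathbb R^d$ by $d\nu_g(y)=|g'(y)|^{-s}\,d\mu(gy)$. Conformality gives $\nu_{\gamma g}=\nu_g$ for $\gamma\in\Gamma$. If $g\infty$ is not an atom of $\mu$, which is the case for almost every $g$, then
$$h(g(y,r))=\int\Big(\frac{2r}{r^2+|y-w|^2}\Big)^s d\nu_g(w).\tag{2.2}$$

### 2.2. Averaging

**Lemma 2.1.** *There is $c_d>0$ such that, for Borel functions $k\ge0$ on $\mathbb U\times\mathbb R^d$ and $f\ge0$ on $\mathbb S^d$,*
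$$\int_{\mathcal G}\!\int k(g^{-1}o,y)f(gy)\,d\nu_g(y)\,dg=c_d\int f\,d\mu\cdot\iint k((b,u),y)\Big(\frac{2u}{u^2+|y-b|^2}\Big)^{d-s}dy\,\frac{db\,du}{u^{d+1}}.$$

*Proof.* Substitute $x=gy$ and integrate first in $g$. Haar measure is invariant under the stabiliser of $o$. Hence, for fixed $x$ and given $g^{-1}o=(b,u)$, the point $g^{-1}x$ is distributed according to the visual measure $c_d\big(2u/(u^2+|y-b|^2)\big)^d dy$. ∎

Let $Q_0=[0,1)^d$ and fix $b_0\in\mathbb R^d$ with $|b_0|=10d$. For large $T$ put
$$Z_T=\{(b,u):|b-b_0|\le1,\ e^{-T}\le u\le2e^{-T}\}.$$
Given $g$, write $(b_\gamma,u_\gamma)=(\gamma g)^{-1}o$. Let $I(g)$ be the finite set of $\gamma\in\Gamma$ for which this point lies in $Z_T$.

Fix a bounded function $\chi\ge0$ that vanishes off $Q_0$ and has positive integral. Lemma 2.1 with $k=1_{Z_T}\otimes\chi$ gives, for bounded $f$,
$$\int f\,d\mu=c_T\int_{\Gamma\backslash\mathcal G}\int\chi(y)\sum_{\gamma\in I(g)}f(\gamma gy)\,d\nu_g(y)\,dg,\qquad c_T\asymp e^{-sT}.\tag{2.3}$$

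### 2.3. Phase formula

Put $N=\lambda e^{-T}$ and $\Phi_\gamma(y)=\lambda\varphi(\gamma gy)$ for $\gamma\in I(g)$. Up to a rotation of the sphere, and with $(b,u)=(b_\gamma,u_\gamma)$,
$$\gamma gy=\frac{(2u(y-b),\,|y-b|^2-u^2)}{|y-b|^2+u^2}=\Big(2u\frac{y-b}{|y-b|^2},\,1\Big)+O_{C^2}(u^2)$$
on the ball $|y|\le3d$. Here $O_{C^2}$ denotes an error measured in the $C^2$ norm. By the chain rule, on this ball,
$$\Phi_\gamma(y)=\text{const}+N\Big\langle v_\gamma,\frac{y-b_\gamma}{|y-b_\gamma|^2}\Big\rangle+O_{C^2}(Ne^{-T}),\tag{2.4}$$
where $|v_\gamma|=2u_\gamma e^T|\nabla\varphi(\gamma g\infty)|\ll1$.

Call $\gamma$ *active* if $|v_\gamma|\ge1/A$. The set $\gamma gQ_0$ lies within $O(e^{-T})$ of $\gamma g\infty$. So if $\gamma$ is not active, then $\psi(\gamma gy)=0$ for $\nu_g$-almost every $y\in Q_0$. Only active elements contribute to (2.3) when $f=e^{i\lambda\varphi}\psi$.

## 3. Geometrically infinite groups: Proof of Theorem 1.2(2) and (3)

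By Selberg's lemma we may pass to a subgroup of finite index and assume that $\Gamma$ is torsion-free. Let $M=\Gamma\backslash\mathbb H^3$, let $\mathcal C$ be its convex core, and let $\pi:M\to\mathcal C$ be the nearest point retraction. Write $\mathcal C_r$ for the $r$-neighbourhood of $\mathcal C$, and $\mathcal N$ for the $2$-neighbourhood of $\partial\mathcal C$.

### 3.1. Geometry of the quotient

We use the following known facts.

**(G1)** The manifold $M$ is topologically tame [Ag, CG]. By Canary's theorems [Ca1, Ca2], it follows that $\delta=2$ and that $M$ is *analytically tame*. This means that $\mathcal C$ is exhausted by compact submanifolds $\mathcal K_i$ whose boundaries have $1$-neighbourhoods of uniformly bounded volume.

**(G2)** There are finitely many cusps [Su2], and $\partial\mathcal C$ has finite area [Ah]. A sufficiently small neighbourhood of a rank one cusp has coordinates
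$$(x,y,t)\in(\mathbb R/\ell\mathbb Z)\times\mathbb R\times[1,\infty)$$
with metric $t^{-2}(dx^2+dy^2+dt^2)$. In it, $\mathcal C=\{y\in J\}$, where $J$ is a compact interval, a closed half-line or $\mathbb R$. The first case occurs exactly when the parabolic point is bounded. Outside a compact set, $\partial\mathcal C$ consists of the finitely many *walls* $\{y=y_0\}$, $y_0\in\partial J$. See [Ma, Chapter 3].

Since $\delta=2$, the function $h$ is harmonic. Let $H(t)$ be the maximum of $h(0,y_0,t)$ over the walls, with $H=0$ if there are none. By (G2) and (2.1):

> $(*)$ Outside a compact set, $\mathcal N$ lies in the cusps. There, the part of $\mathcal N$ at heights $[t,t+dt]$ has volume $O(t^{-2}dt)$, and $h\ll H(t)$ on it.

We also record two elementary bounds.

First, *$h$ is bounded in the cusp of a bounded parabolic point.* Choose $g$ with $g\infty$ equal to that point, which is not an atom. By cocompactness of the stabiliser, unit discs have uniformly bounded $\nu_g$-measure. So (2.2) is bounded for $r\ge1$.

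Second,
$$h(z)\le4e^{-2d(z,\mathcal C)}h(\pi z).\tag{3.1}$$
To see this for $z\notin\mathcal C$, choose a frame in which $\pi z=(0,1)$ and $z$ lies vertically above it. Then $\Lambda$ lies in the closed unit disc, and (3.1) follows from (2.2).

### 3.2. Energy estimates

**Lemma 3.1.** *For $0<p<1$ and all $K>0$,*
$$\int_{\mathcal C_1\cap\{h<K\}}h^{p-2}|\nabla h|^2\ll_p\int_{\mathcal N}\min(h,K)^p .$$

*Proof.* Let $\zeta$ be a compactly supported Lipschitz function. Test $\Delta h=0$ against $\zeta^2(h^{p-1}-K^{p-1})_+$ and apply Cauchy–Schwarz. This gives
$$\int_{\{h<K\}}\zeta^2h^{p-2}|\nabla h|^2\le\frac4{(1-p)^2}\int_{\{h<K\}}h^p|\nabla\zeta|^2.\tag{3.2}$$

On $\mathcal C_2$, the functions $z\mapsto(1-d(\pi z,\mathcal K_i))_+$ are $1$-Lipschitz and have bounded support. Their gradients are supported within distance $3$ of $\partial\mathcal K_i$. By (G1) and the Bishop–Gromov inequality, their energies are bounded.

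Pass to a subsequence whose gradients have disjoint supports, and let $\zeta_n$ be the average of the first $n$ terms. Then $\zeta_n\to1$ pointwise and $\int_{\mathcal C_2}|\nabla\zeta_n|^2\ll1/n$. Apply (3.2) to $\zeta=\zeta_n\cdot(1-d(\cdot,\mathcal C_1))_+$ and use Fatou's lemma. ∎

Estimate (2.1) gives only $H(t)\ll t^2$. The next lemma improves this to almost linear growth.

**Lemma 3.2.** *For every $\beta>1$ we have $H(t)\ll_\beta t^\beta$.*

*Proof.* Assume $\beta<2$ and fix $p\in(1/\beta,1)$. If the claim fails, there are arbitrarily large $L$ such that
$$H(t)\le H(L)(t/L)^\beta\qquad(1\le t\le L).\tag{3.3}$$
In particular $H(L)\gg L^\beta$. Since $h$ is bounded in bounded cusps, for large $L$ the value $H(L)$ is attained in a cusp where $J$ is a half-line. We take $J=[0,\infty)$.

Fix a small $\eta>0$. In the rest of the proof, implied constants do not depend on $\eta$, and $o(1)$ refers to $L\to\infty$ with $\eta$ fixed. By (2.1), there is $c_0\in(0,1)$ such that
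$$h\ge K:=c_0\eta^2H(L)\quad\text{on }\{0\le y\le L,\ t=\eta L\}.$$
Let $v(y,t)$ be the average over $x$ of $\min(h/K,1)$, and put
$$\mathcal E=\int_1^\infty\!\!\int_0^\infty(v_y^2+v_t^2)\,dy\,\frac{dt}t .$$

*Upper bound.* We have $\mathcal E\ll K^{-2}\int_{\mathcal C\cap\{h<K\}}|\nabla h|^2$. Put $L_1=(c_0\eta^2)^{1/\beta}L$, so that (3.3) reads $H(t)/K\le(t/L_1)^\beta$. By Lemma 3.1 and $(*)$,
$$\mathcal E\ll\int_{\mathcal N}\min(h/K,1)^p\ll K^{-p}+\int_1^\infty\min(t/L_1,1)^{p\beta}\frac{dt}{t^2}.$$
As $p\beta>1$, we obtain, for large $L$,
$$\mathcal E\ll\eta^{-2/\beta}L^{-1}.\tag{3.4}$$

*Lower bound.* There is $t_*\in[1,\sqrt L]$ with $\int_0^Lv_y(y,t_*)^2dy\le2\mathcal E/\log L$. By (3.4) and Cauchy–Schwarz, $v(\cdot,t_*)$ varies by $o(1)$ on $[0,L]$. Also $v(0,t_*)\ll(\sqrt L/L_1)^\beta=o(1)$.

On the other hand, $v(y,\eta L)=1$ for $0\le y\le L$. For each such $y$, therefore,
$$\frac12\le\int_{t_*}^{\eta L}|v_t|\,dt\le\eta L\Big(\int_1^\infty v_t^2\,\frac{dt}t\Big)^{1/2}.$$
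Squaring and integrating in $y$ gives $\mathcal E\ge\eta^{-2}L^{-1}/4$. Since $\beta>1$, this contradicts (3.4) when $\eta$ is small. ∎

By $(*)$ and Lemma 3.2, $\int_{\mathcal N}h^p<\infty$ for $0<p<1$. Letting $K\to\infty$ in Lemma 3.1 gives
$$\int_{\mathcal C_1}h^p|\nabla\log h|^2<\infty\qquad(0<p<1).\tag{3.5}$$

**Proposition 3.3.** *Let $B_S\subset M$ be the ball of radius $S$ about the image of $o$. For $\varepsilon\in(0,1)$ and $K,S\ge1$,*
$$\int_{B_S\cap\{h\le K\}}|\nabla h|^2\ll_\varepsilon K^{1+\varepsilon}e^{\varepsilon S}.$$

*Proof.* On $\mathcal C_1$, use (3.5) with $p=1-\varepsilon$. Elsewhere $|\nabla h|^2\le4Kh$ on $\{h\le K\}$, so it suffices to bound $\int_{B_S\setminus\mathcal C_1}h$.

Let $f=h\cdot1_{\mathcal N\cap B_{S+C}}$ for a large constant $C$. Heights in $B_{S+C}$ are $O(e^S)$, so $(*)$ and Lemma 3.2 give $\int_Mf\ll e^{\varepsilon S/2}$. If $z\in B_S$ and $j\le d(z,\mathcal C)\le j+1$ with $j\geq 1$, then (3.1) and (2.1) give
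$$h(z)\ll e^{-2j}\int_{B(z,j+2)}f,$$
where the integral is taken in $\mathbb H^3$. The ball has volume $O(e^{2j})$, so the right side has integral $O(\int_Mf)$ over $z\in M$. Now sum over the $O(S)$ possible values of $j$. ∎

### 3.3. The thin part and moments of $h$

Fix a thick–thin decomposition of $M$, and let $\rho(z)$ be the distance from $z$ to the thick part.

**Lemma 3.4.** *Let $\eta\in(0,1)$ and $\beta\in(1,2)$. If $|\nabla\log h(z)|\ge\eta$, then $h(z)\ll_{\eta,\beta}e^{\beta\rho(z)}$.*

*Proof.* By Lemma 3.2, $h\ll e^{\beta\rho}$ on $\partial\mathcal C$. Since $\rho$ is $1$-Lipschitz, (3.1) extends this bound to all of $M\setminus\mathcal C$.

Let $z\in\mathcal C$, and let $V(z)$ be the volume of the ball of radius $3$ about $z$ in $M$. By (2.1), $|\nabla\log h|\ge\eta/2$ on a ball of radius $\asymp\eta$ about $z$. Apply (3.5) with $p=1/\beta$, together with Bishop–Gromov, to get
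$$h(z)\ll_{\eta,\beta}V(z)^{-\beta}.\tag{3.6}$$
This settles the case $\rho(z)\le2$. The case of a rank two cusp is also settled, since $h$ is bounded there.

Otherwise $z$ lies in a Margulis tube or a rank one cusp. For $0\le u\le\rho(z)-1$, let $\mathcal T_u$ be the flat torus or cylinder $\{\rho=u\}$ in that component. Its systole is $\gg e^{-u}$.

If $\operatorname{diam}\mathcal T_u\ge1$, every unit disc in $\mathcal T_u$ has area $\gg e^{-u}$. Indeed, it contains a strip of width $\gg e^{-u}$ about a minimising segment of length $1/2$, and this strip is embedded. Hence $V\gg e^{-u}$ within distance $1$ of $\mathcal T_u$. So (3.6) proves the lemma if $\operatorname{diam}\mathcal T_{\rho(z)-1}\ge1$.

In the remaining case $z$ lies in a tube. Let $u$ be least such that $\operatorname{diam}\mathcal T_u\le1$. Either $u=0$ or the diameter equals $1$, so $V\gg e^{-u}$ on $\mathcal T_u$. The solid torus bounded by $\mathcal T_u$ contains the unit ball about $z$, on which $h$ oscillates by $\gg\eta^2h(z)$.

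By the maximum principle and (2.1), $h\asymp h(z)$ on $\mathcal T_u$, and $h$ oscillates there by $\gg\eta^2h(z)$. So some $z_0\in\mathcal T_u$ has $|\nabla\log h(z_0)|\gg\eta^2$. Apply (3.6) at $z_0$, or the first paragraph if $z_0\notin\mathcal C$. This gives $h(z)\asymp h(z_0)\ll e^{\beta u}\le e^{\beta\rho(z)}$. ∎

**Proposition 3.5.** *For $1<m<2$ and $\varepsilon>0$, the mean of $h^m$ over the sphere of radius $S$ about $o$ in $\mathbb H^3$ is $O_{m,\varepsilon}(e^{\varepsilon S})$.*

*Proof.* Fix $\sigma\in(m,2)$. Lemma 3.4 with $\beta=\sigma/m$ gives
$$\Delta h^m=m(m-1)h^m|\nabla\log h|^2\le\varepsilon h^m+Ce^{\sigma\rho}.$$

We absorb the last term with a Margulis function. In a cusp, put $\omega=e^{\sigma\rho}$. In a tube of radius $r_0$, put $\omega=(\cosh r_0/\cosh r)^\sigma$, where $r$ is the distance to the core geodesic. Then $\Delta\omega$ equals $(\sigma^2-2\sigma)\omega$ and $(\sigma^2\tanh^2r-2\sigma)\omega$ respectively. In both cases,
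$$\omega\asymp e^{\sigma\rho},\qquad|\nabla\omega|\le\sigma\omega,\qquad\Delta\omega\le-\sigma(2-\sigma)\omega .$$

Let $\Theta\ge0$ be smooth, vanish near $1$, and satisfy $\Theta(x)=x$ for $x\ge2$. Extend $\omega_1=\Theta(\omega)$ by zero to the thick part. Then $\Delta\omega_1\le C-ce^{\sigma\rho}$ on $M$ for some $c>0$. For suitable constants $C_1,C_2>0$, the function $F=h^m+C_1\omega_1+C_2$ therefore satisfies $\Delta F\le\varepsilon F$.

Let $\bar F(S)$ be the spherical mean of $F$. The radial function $\phi(S)=\sinh(S\sqrt{1+\varepsilon})/\sinh S$ satisfies $\Delta\phi=\varepsilon\phi$. Green's formula gives $\bar F'\phi-\bar F\phi'\le0$. Hence $\bar F\ll\phi\ll e^{\varepsilon S}$. ∎

### 3.4. Separation of phases

For the rest of this section take
$$e^T=\lambda^{1/3},\qquad N=\lambda^{2/3}=e^{2T}.$$

**Proposition 3.6.** *For each active $\gamma\in I(g)$, let $a_\gamma\in C^1(\mathbb R^2)$ be supported in $Q_0$ with $\|a_\gamma\|_{C^1}\ll1$. Then*
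$$\int\Big|\sum_{\gamma\text{ active}}a_\gamma e^{i\Phi_\gamma}\Big|^2dy\ll T\,\#I(g).$$

*Proof.* Consider two active elements, with data $(b,v,\Phi,a)$ and $(\tilde b,\tilde v,\tilde\Phi,\tilde a)$. Put $\Psi=\Phi-\tilde\Phi$. We claim that, for a large constant $C$,
$$\Big|\int a\,\bar{\tilde a}\,e^{i\Psi}dy\Big|\ll\frac T{N|b-\tilde b|}\qquad\text{if }|b-\tilde b|\ge Ce^{-T}.\tag{3.7}$$

Identify $\mathbb R^2$ with $\mathbb C$. The main term in (2.4) is then $N\operatorname{Re}\big(v/(y-b)\big)$. Write $v=\alpha^2$ and $\tilde v=\tilde\alpha^2$, choosing signs so that $|\alpha+\tilde\alpha|\ge\max(|\alpha|,|\tilde\alpha|)$. With $\partial$ denoting the complex derivative,
$$-\frac{2\,\partial\Psi}N=\frac{\alpha^2}{(y-b)^2}-\frac{\tilde\alpha^2}{(y-\tilde b)^2}+O_{C^1}(e^{-T})=w(y)\big(l(y)+O_{C^1}(e^{-T})\big),$$
where
$$l(y)=(\alpha-\tilde\alpha)(y-\tilde b)+\tilde\alpha(b-\tilde b),\qquad w(y)=\frac{\alpha(y-\tilde b)+\tilde\alpha(y-b)}{(y-b)^2(y-\tilde b)^2}.$$
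Here $|w|\asymp1$ and $|w'|\ll1$ on $Q_0$, because $|b-\tilde b|\le2$ and $|y-\tilde b|\ge12$.

Put $D=N(|\alpha-\tilde\alpha|+|b-\tilde b|)$. Then $|\nabla\Psi|+|\nabla^2\Psi|\ll D$ on $Q_0$. There are two cases.

- If $|\alpha-\tilde\alpha|\le c|b-\tilde b|$ with $c$ small, then $|\nabla\Psi|\gg D$ on $Q_0$.
- Otherwise, the map $l+O_{C^1}(e^{-T})$ multiplies distances in $Q_0$ by a factor $\gg D/N$, provided $C$ is large.

In both cases,
$$\operatorname{Leb}\{y\in Q_0:|\nabla\Psi|\le\tau D\}\ll\tau^2\qquad(\tau>0).$$
Now write
$$e^{i\Psi}=\frac{De^{i\Psi}-i\nabla\Psi\cdot\nabla e^{i\Psi}}{D+|\nabla\Psi|^2}$$
and integrate the second term by parts. The integral in (3.7) is at most a constant times
$$\int_{Q_0}\frac{D\,dy}{D+|\nabla\Psi|^2}\ll\frac{\log D}D .$$
Since $N|b-\tilde b|\le D\ll N$, this proves (3.7).

The orbit $\Gamma o$ is uniformly separated. So for $r\ge e^{-T}$, at most $O(r^2e^{2T})$ elements of $I(g)$ have $|\tilde b-b|\le r$. Summing over dyadic $r$, each row of the expanded square contributes $O(1+Te^{2T}/N)=O(T)$. ∎

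### 3.5. Conclusion of the proof

Use (2.3) with $\chi$ smooth. We first replace $\nu_g$ by a derivative of $h$.

Let $P_r(y)=\big(2r/(r^2+|y|^2)\big)^2$ and $W_r=r\,\partial_rP_r$. Then $|W_r|\le2P_r$, and by (2.2),
$$|W_r*\nu_g(y)|\le|\nabla h|(g(y,r)).\tag{3.8}$$
The kernel $P_1$ is a positive mixture of centred Gaussians, so its Fourier transform has strictly negative radial derivative away from $0$. Since $P_r(y)=r^{-2}P_1(y/r)$, we get
$$\int W_r(y)e^{-i\langle\xi,y\rangle}dy=\varpi(r|\xi|),$$
with $\varpi$ smooth and nowhere zero on $(0,\infty)$.

Take $r=1/N$. For active $\gamma$, (2.4) gives $|\nabla\Phi_\gamma|\asymp N$ and $|\nabla^2\Phi_\gamma|\ll N$. Hence
$$a_\gamma(y)=\frac{\chi(y)\psi(\gamma gy)}{\varpi(r|\nabla\Phi_\gamma(y)|)}$$
has bounded $C^1$ norm. We claim that
$$W_r*(a_\gamma e^{i\Phi_\gamma})(y)=\chi(y)\psi(\gamma gy)e^{i\Phi_\gamma(y)}+O\big(TN^{-1}(1+|y|)^{-4}\big).\tag{3.9}$$
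For $|y|\le5$, Taylor's formula bounds the error by
$$C\int P_r(w)\min(1,|w|+N|w|^2)\,dw\ll T/N.$$
For $|y|>5$, the main term vanishes and the convolution is $O(r^2|y|^{-4})$. This proves (3.9).

We also need an unfolding identity. For a $\Gamma$-invariant $f\ge0$ on $\mathbb H^3$, let $\bar f(S)$ be its mean on the sphere of radius $S$ about $o$. For $z\in\mathbb U$,
$$\int_{\Gamma\backslash\mathcal G}\#I(g)f(gz)\,dg=\int_{Z_T}\bar f(d(z',z))\,dz',\qquad\operatorname{vol}Z_T\asymp e^{2T}\asymp c_T^{-1}.\tag{3.10}$$

By (2.2), $\int(1+|y|)^{-4}d\nu_g\ll h(g(0,1))$. Also $\bar h=1$, since $h$ is harmonic. So the errors in (3.9) contribute $O(T/N)$ to (2.3). Put $F_g=\sum_{\gamma\text{ active}}a_\gamma e^{i\Phi_\gamma}$. Moving the convolution onto $\nu_g$ and using (3.8), we obtain
$$\Big|\int e^{i\lambda\varphi}\psi\,d\mu\Big|\le c_T\int_{\Gamma\backslash\mathcal G}\int_{Q_0}|F_g(y)|\,|\nabla h|(g(y,r))\,dy\,dg+O(T/N).$$

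Let $1\le K\le\lambda$, and split the integral according to the size of $h(g(y,r))$. Note that $d(z',(y,r))=\log\lambda+O(1)$ for $z'\in Z_T$ and $y\in Q_0$.

*The part where $h>K$.* Use $|F_g|\ll\#I(g)$ and $|\nabla h|\le2K^{1-m}h^m$, with $m$ close to $2$. By (3.10) and Proposition 3.5, the contribution is $O_\varepsilon(\lambda^\varepsilon K^{-1})$ for every $\varepsilon>0$.

*The part where $h\le K$.* If $I(g)\ne\emptyset$, then $g(y,r)$ projects into $B_S$ with $S=\log\lambda+O(1)$. For each $y$, the map $g\mapsto g(y,r)$ sends $dg$ to the volume of $M$. By Cauchy–Schwarz, Proposition 3.6, (3.10) and Proposition 3.3, the contribution is
$$\ll c_T\,(Te^{2T})^{1/2}\Big(\int_{B_S\cap\{h\le K\}}|\nabla h|^2\Big)^{1/2}\ll_\varepsilon\lambda^{-1/3+\varepsilon}K^{1/2}.$$

The choice $K=\lambda^{2/9}$ proves Theorem 1.2(2).

If the injectivity radius is bounded below, then $\rho$ is bounded. By Lemma 3.4, $|\nabla\log h|<\varepsilon$ wherever $h>C_\varepsilon$. Hence $h\ll_\varepsilon e^{\varepsilon S}$ on $B_S$. Taking $K$ to be a large multiple of $\lambda^\varepsilon$ makes the first part vanish. This proves Theorem 1.2(3). ∎

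## 4. General discrete groups: Proof of Theorem 1.5

In this section we use (2.3) with
$$\chi=1_{Q_0},\qquad N=e^T=\lambda^{1/2}.$$
The word *sphere* means a $(d-1)$-sphere or a hyperplane in $\mathbb R^d$.

The set $X_R$ is invariant under the normaliser of $\Gamma$. Visual metrics based at points a distance $r$ apart are $e^r$-bi-Lipschitz. Hence the $r$-neighbourhood of $X_R$ lies in $X_{R'}$ for some $R'=R'(R,r)$.

### 4.1. Regular cubes and flattening

Fix an integer $L\ge4$. A *cube of level $k$* is an $L$-adic cube of side $L^{-k}$. Its *children* are the cubes of level $k+1$ that it contains. We write $Q_k(y)$ for the cube of level $k$ containing $y$.

**Definition 4.1.** A cube $Q$ of level $k$ is *$(\varepsilon,c)$-regular* for a measure $\nu$ if the following hold.

- **(R1)** For every sphere $\Sigma$, some child $Q'$ has $\nu(Q')\ge c\nu(Q)$ and $\operatorname{dist}(Q',\Sigma)>L^{-k-1}$.
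- **(R2)** For every unit vector $e$ there are children $Q',Q''$, each of mass at least $c\nu(Q)$, such that
$$|\langle e,y'-y''\rangle|\ge\varepsilon|y'-y''|\ge\varepsilon L^{-k-1}\qquad(y'\in Q',\ y''\in Q'').$$

For the next statement, fix $k_0\le k_1$. Subdivide the cube of side $L^{k_1}/d$ centred at $0$ in the $L$-adic way. We call the pieces of side $L^k/d$ *frequency cubes of level $k$*.

**Proposition 4.2 (Flattening).** *Let $B=6(1+16d/\varepsilon)^d$. There is $q=q(d,L,\varepsilon,c)\in(1,2]$ with the following property.*

*Let $\nu$ be a finite measure on a cube $Q$ of level $k_0$. Let $\iota(y)$ be the number of $k\in(k_0,k_1]$ for which $Q_k(y)$ is not $(\varepsilon,c)$-regular. Let $(\xi_\gamma)$ be a finite family in the frequency cube of level $k_1$, and let $|a_\gamma|\le1$. Then*
$$\int_Q\Big|\sum_\gamma a_\gamma e^{i\langle\xi_\gamma,y\rangle}\Big|^qL^{-d(q-1)\iota(y)}\,d\nu(y)\le B^{(q-1)(k_1-k_0)}\,\nu(Q)\sum_Dn_D^q .$$
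*Here $D$ ranges over frequency cubes of level $k_0$, and $n_D=\#\{\gamma:\xi_\gamma\in D\}$.*

The proof is in Appendix A. It will matter that $B$ does not depend on $L$.

**Lemma 4.3.** *Let $\varepsilon=1/(20R^2)$. For $L$ large in terms of $R$ and $d$, there is $c=c(R,L,d,s)>0$ such that the following holds. Let $Q=Q_k(y)$. Suppose that $\operatorname{dist}(y,\partial Q)\ge L^{-k-1/4}$ and that $g(y,r)\in X_R$ for some $r\in[L^{-k-2/3},L^{-k-1/3}]$. Then $Q$ is $(\varepsilon,c)$-regular for $\nu_g$.*

*Proof.* Put $z=g(y,r)$. Let $\mu_z$ be the measure of mass $h(z)$ whose density with respect to $\mu$ is the integrand defining $h(z)$. An element of $\Gamma$ that moves $z$ by at most $R$ is $e^R$-Lipschitz in the visual metric at $z$. It changes $\mu_z$-measure by a factor of at most $e^{sR}$.

For any $\tau\in(0,1)$, some visual ball of radius $\tau$ has mass $\gg\tau^dh(z)$. Let $\Sigma$ be a sphere. Apply Definition 1.4 to the centre of this ball, to $x'=g\infty$, and to $g\Sigma$. Take $\tau$ small in terms of $R$ and $L$. We obtain $w\in\mathbb R^d$ with
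$$|w-y|\le2Rr,\qquad\operatorname{dist}(w,\Sigma)\ge\frac r{2R},\qquad\nu_g(B(w,r/L))\gg_{R,L}r^sh(z).$$
By (2.2), $r^sh(z)\gg_L\nu_g(Q)$.

For large $L$, the ball $B(w,r/L)$ lies in $Q$ and meets at most $3^d$ children. One of them has mass $\gg_{R,L}\nu_g(Q)$. This child lies within $(1+\sqrt d)L^{-k-1}\le r/(10R)$ of $w$. This proves (R1).

For (R2), obtain $w'$ and $Q'$ from any sphere. Then obtain $Q''$ from the hyperplane through $w'$ orthogonal to $e$. For $y'\in Q'$ and $y''\in Q''$ we have
$$|\langle e,y'-y''\rangle|\ge r/(4R)\ge L^{-k-1},\qquad|y'-y''|\le5Rr.\qquad∎$$

### 4.2. The exceptional set

Formula (2.3) defines a probability measure $\mathbb P$ on triples $(g,\gamma,y)$. Here $g$ lies in a fundamental domain for $\Gamma$, $\gamma\in I(g)$ and $y\in Q_0$. By Lemma 2.1, the point $x=\gamma gy$ has law $\mu$, and $y$ has bounded density with respect to Lebesgue measure.

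The ray from $(b_\gamma,u_\gamma)$ to $y$ is within $O(1)$ of $(b_\gamma,e^{-t})$ at time $T-t$, and within $O(1)$ of $(y,e^{-t})$ at time $T+t$. So there is $R'=R'(R)$ such that, if $x\notin E(R,\theta,3T)$, each of the sets
$$\{t\in[0,T]:g(b_\gamma,e^{-t})\notin X_{R'}\},\qquad\{t\in[0,2T]:g(y,e^{-t})\notin X_{R'}\}\tag{4.1}$$
has length at most $3\theta T$.

**Lemma 4.4.** *Given $R$ and $\theta$, there is $\varepsilon>0$ such that for every sufficiently large $L$ there are $c,\kappa>0$ with the following property. Let $n=\lfloor2T/\log L\rfloor$. Outside a set of $\mathbb P$-measure at most $\mu(E(R,\theta,3T))+O(N^{-\kappa})$, at most $10\theta T/\log L$ of the cubes $Q_k(y)$, $0\le k<n$, fail to be $(\varepsilon,c)$-regular for $\nu_g$.*

*Proof.* Apply Lemma 4.3 with $R'$. If $x\notin E(R,\theta,3T)$, then by (4.1) at most $9\theta T/\log L$ levels have no suitable $r$.

The event $\operatorname{dist}(y,\partial Q_k(y))<L^{-k-1/4}$ is contained in an event that depends only on the $(k+1)$-st digits of $y$ and has Lebesgue measure at most $4dL^{-1/4}$. These larger events are independent. So more than $\theta n/2$ of them occur with probability
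$$\ll2^n(4dL^{-1/4})^{\theta n/2}\le2^{-n}$$
when $L$ is large. ∎

### 4.3. Separation of frequencies

Let $\theta_1=1/100$, and let $R_1$ be given by the hypothesis of the theorem. Fix a base $L_1$ and regularity constants as in Lemma 4.4. Put $n_1=\lfloor T/(6\log L_1)\rfloor$. For a fixed frame $g$, we define three objects.

- Let $Y_1$ be the set of $y\in Q_0$ for which at most $T/(10\log L_1)$ of the cubes $Q_k(y)$, $k<n_1$, are irregular in base $L_1$.
- Let $J$ be the set of active $\gamma\in I(g)$ such that $g(b_\gamma,e^{-t})\in X_{R_1'}$ for at least half of the times $t\in[0,T/12]$.
- Let $\beta_g$ be the measure on $\mathbb U$ obtained by placing mass $\min(u_\gamma e^T,u_\gamma^{-1}e^{-T})^{s+1}$ at $(b_\gamma,u_\gamma)$, for each $\gamma\in\Gamma$ with $|b_\gamma-b_0|\le2$ and $u_\gamma\le1$.

By (4.1), an active $\gamma$ belongs to $J$ whenever $\gamma gy\notin E(R_1,\theta_1,3T)$ for some $y\in Q_0$. The total mass $|\beta_g|$ satisfies $\#I(g)\ll|\beta_g|$. Lemma 2.1 gives
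$$c_T\int_{\Gamma\backslash\mathcal G}|\beta_g|\,\nu_g(Q_0)\,dg\ll1.\tag{4.2}$$

**Lemma 4.5.** *There is $\alpha>0$, independent of $g$ and $\lambda$, such that for every sphere $\Sigma$ and every $\gamma\in J$,*
$$\nu_g\{y\in Y_1:\operatorname{dist}(y,\Sigma)\le N^{-1/6}\}\ll N^{-\alpha}\nu_g(Q_0),\tag{4.3}$$
$$\#\{\tilde\gamma\in I(g):|b_{\tilde\gamma}-b_\gamma|\le N^{-1/12}\}\ll N^{-\alpha}|\beta_g|.\tag{4.4}$$

*Proof.* Let $j_k(y)$ be the number of regular cubes among $Q_0(y),\dots,Q_{k-1}(y)$. By (R1), the quantity
$$\int_{Q_0}(1-c)^{-j_k(y)}\,1\big[\operatorname{dist}(Q_k(y),\Sigma)\le L_1^{-k}\big]\,d\nu_g(y)$$
does not increase with $k$. On $Y_1$ we have $j_{n_1}\ge T/(15\log L_1)-1$. This proves (4.3).

For (4.4), put $b=b_\gamma$. Let $D(r)\subset\mathbb U$ be the Euclidean half-ball of radius $r$ centred at $(b,0)$. Suppose that $g(b,r)\in X_{R_1'}$, and rescale so that $(b,r)$ becomes $(0,1)$. By Definition 1.4, some $\gamma_0\in g^{-1}\Gamma g$ moves $(0,1)$ by at most $R_1'$ and satisfies $1/(2R_1')\le|\gamma_0(0)|\le2R_1'$.

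The isometries with these two properties form a compact set. So there is $K=K(R_1')>1$ such that, in the original coordinates, $\gamma_0$ maps $D(r/K)$ into $D(Kr)\setminus D(r/K)$ and changes heights there by a factor of at most $K$. Also $\gamma_0$ permutes the orbit $g^{-1}\Gamma o$. Hence, if $Kr\le1$,
$$\beta_g(D(Kr))\ge(1+K^{-s-1})\,\beta_g(D(r/K)).$$

As $\gamma\in J$, this applies with $r=e^{-t}$ for $\gg T$ values of $t\in[\log K,\,T/12-\log2K]$ that are at least $2\log K$ apart. Iterating gives $\beta_g(D(2N^{-1/12}))\ll N^{-\alpha}|\beta_g|$. Each element counted in (4.4) contributes $\gg1$ to this mass. ∎

Let $\mathcal P(y)$ be the number of pairs $(\gamma,\tilde\gamma)\in J^2$ with $|\nabla\Phi_\gamma(y)-\nabla\Phi_{\tilde\gamma}(y)|\le N^{7/10}$.

**Lemma 4.6.** *We have $\int_{Y_1}\mathcal P\,d\nu_g\ll N^{-\alpha}|\beta_g|^2\nu_g(Q_0)$.*

*Proof.* Write $b,\tilde b$ for $b_\gamma,b_{\tilde\gamma}$. By (4.4), it is enough to consider pairs with $|b-\tilde b|>N^{-1/12}$.

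By (2.4), $|\nabla\Phi_\gamma(y)|=N|v_\gamma|\,|y-b|^{-2}+O(1)$. Put $t=|v_\gamma|/|v_{\tilde\gamma}|\asymp1$ and
$$F(y)=t|y-\tilde b|^2-|y-b|^2 .$$
If the pair is counted at $y$, then $|F(y)|\ll N^{-3/10}$. The identity
$$\tfrac14|\nabla F|^2=t|b-\tilde b|^2+(t-1)F$$
then gives $|\nabla F(y)|\gg N^{-1/12}$. Since $\nabla^2F$ is bounded, $y$ is within $O(N^{-3/10+1/12})$, and hence within $N^{-1/6}$, of the sphere $\{F=0\}$. Now apply (4.3). ∎

### 4.4. Conclusion of the proof of Theorem 1.5

Let $\theta_2=\alpha/(40d)$, and let $R_2$ be given by the hypothesis. Lemma 4.4 provides $\varepsilon$, and hence the constant $B$ of Proposition 4.2. Choose the base $L$ to be a power of $L_1$, large enough for Lemma 4.4 and such that $B\le L^{\alpha/8}$. This fixes $c$ and $q$.

Let $Y_2$ be the set of $y\in Q_0$ with at most $10\theta_2T/\log L$ irregular cubes of level less than $n=\lfloor2T/\log L\rfloor$. Put $k_0=\lfloor2T/(3\log L)\rfloor$ and $k_1=n-1$. Then $B^{k_1-k_0}\le N^{\alpha/4}$, and $L^{d\iota(y)}\le N^{\alpha/4}$ on $Y_2$.

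The set $Y_1$ is a union of cubes $Q$ of level $k_0$ in base $L$, and these have side $\asymp N^{-2/3}$. On each of them, expand the phases about the centre $y_Q$:
$$\sum_{\gamma\in J}\psi(\gamma gy)e^{i\Phi_\gamma(y)}=G(y)+O(N^{-1/3}|\beta_g|),\qquad G(y)=\sum_{\gamma\in J}a_{\gamma,Q}\,e^{i\langle\nabla\Phi_\gamma(y_Q),y\rangle},$$
where $|a_{\gamma,Q}|\le A$.

The frequencies are $O(N)$, so they lie in the frequency cube of level $k_1$. Frequency cubes of level $k_0$ have diameter at most $N^{2/3}$, and $\nabla\Phi_\gamma$ varies by $O(N^{1/3})$ on $Q$. Hence $\sum_Dn_D^2\le\mathcal P(y)$ for every $y\in Q$. By Hölder's inequality,
$$\sum_Dn_D^q\le(\#J)^{2-q}\,\mathcal P(y)^{q-1}.$$

Apply Proposition 4.2 and sum over $Q\subset Y_1$. Then use Jensen's inequality and Lemma 4.6:
$$\int_{Y_1\cap Y_2}|G|^q\,d\nu_g\ll N^{\alpha(q-1)/2}|\beta_g|^{2-q}\int_{Y_1}\mathcal P^{q-1}d\nu_g\ll N^{-\alpha(q-1)/2}|\beta_g|^q\,\nu_g(Q_0).$$
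By Hölder's inequality again,
$$\int_{Y_1\cap Y_2}|G|\,d\nu_g\ll N^{-\alpha(q-1)/(2q)}|\beta_g|\,\nu_g(Q_0).$$

Insert this in (2.3) and use (4.2). The remaining terms have $y\notin Y_1\cap Y_2$, or $\gamma$ active and not in $J$. They contribute at most $A$ times their $\mathbb P$-measure, which is bounded by Lemma 4.4 and (4.1). So for some $\kappa>0$ independent of $A$,
$$\Big|\int e^{i\lambda\varphi}\psi\,d\mu\Big|\ll\lambda^{-\kappa}+\sum_{j=1}^2\mu\big(E(R_j,\theta_j,\tfrac32\log\lambda)\big).$$
Both parts of the theorem follow. ∎

### 4.5. Proof of Corollary 1.6

If $\Gamma$ is Zariski dense, then every bounded set lies in some $X_R$. To see this, allow $\Sigma$ to degenerate to a point, so that the triples $(x,x',\Sigma)$ form a compact space. For each triple, the isometries sending $x$ into $\Sigma\cup\{x'\}$ form a proper algebraic subset. Some $\gamma\in\Gamma$ avoids it, and the same $\gamma$ works for nearby triples. So finitely many elements suffice.

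*Geometrically finite groups.* We use Khalil's recurrence theorem [Kh, Theorem 1.11]. It gives $\beta>0$ and, for each $\varepsilon>0$, a compact set $K$ with the following property. In a unit unstable ball centred in the non-wandering set, the points whose orbits spend at least a proportion $\theta$ of the time $[0,T]$ outside $K$ have conditional Patterson–Sullivan measure $O(e^{-(\beta\theta-\varepsilon)T})$.

The forward endpoints of finitely many such balls cover $\Lambda$. On each ball, the conditional measure is comparable to $\mu$, and the orbits stay within bounded distance of the rays $x_t$. Taking $\varepsilon=\beta\theta/2$ verifies the hypothesis of Theorem 1.5(1).

*Normal subgroups.* Let $\Gamma$ be infinite and normal in a Zariski dense convex cocompact group $\Gamma_0$. The two groups have the same limit set. Also $\Gamma$ is Zariski dense, because $\mathfrak{so}(d+1,1)$ is simple. The sets $X_R$ for $\Gamma$ are $\Gamma_0$-invariant, and $\Gamma_0$ acts cocompactly on the convex hull of $\Lambda$. So for large $R$, all rays from $o$ to $\Lambda$ lie in $X_R$. Then $\mu(E(R,\theta,T))=0$.

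*Finite Bowen–Margulis–Sullivan measure.* This measure is ergodic [Ro]. Apply Birkhoff's theorem to a compact set of normalised measure greater than $1-\theta/2$. For large $R$, it shows that $\mu$-almost every $x$ lies outside $E(R,\theta,T)$ for all large $T$. So Theorem 1.5(2) applies. ∎

## 5. Infinitely generated groups: Proof of Theorem 1.7

We construct classical Schottky groups $\Gamma_1<\Gamma_2<\cdots$, each of exponent less than $1/4$, and open balls $B_1\supset B_2\supset\cdots$. Start with a Zariski dense $\Gamma_1$ whose defining balls are very small, and put $B_0=\mathbb S^d$. Suppose that $\Gamma_k$ and $B_{k-1}$ are given.

*Choice of $B_k$.* Take a closed ball $B'\subset B_{k-1}$ disjoint from the defining balls of $\Gamma_k$. As the exponent of $\Gamma_k$ is less than $1/4$, there is a finite set $F_k\subset\Gamma_k$ with
$$\sum_{\gamma\in\Gamma_k\setminus F_k}\sup_{B'}|\gamma'|^{1/4}<1/k.\tag{5.1}$$
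By Dirichlet's theorem there is $L_k$ with the following property. For any $\#F_k$ real numbers, some integer in $[k,L_k]$ multiplies each of them to within $1/k$ of $\mathbb Z$. Choose $B_k\subset B'$ so small that $\operatorname{diam}\gamma B_k\le1/(kL_k)$ for all $\gamma\in F_k$.

*Choice of $\Gamma_{k+1}$.* Take a classical Schottky group of exponent greater than $1/4$, conjugated so that its defining balls lie in $B_k$. Multiplying their radii by $t\in(0,1]$ gives a continuous family of Schottky groups $H_t$.

The exponent of $\Gamma_k*H_t$ is continuous in $t$ [Mc], and exceeds $1/4$ at $t=1$. It is less than $1/4$ for small $t$. Indeed, each new generator has derivative $O(t^2)$ outside its original source ball, while $\sum_{\Gamma_k}\sup_{B'}|\gamma'|^s<\infty$ for some $s<1/4$. So the Poincaré series at $s$ is dominated by a convergent geometric series.

Let $t_0$ be the least parameter with exponent $1/4$. The group $\Gamma_k*H_{t_0}$ is convex cocompact, so its Poincaré series diverges at $1/4$. By Fatou's lemma, there is $t<t_0$ for which the series at $1/4$ exceeds $k$. Put $\Gamma_{k+1}=\Gamma_k*H_t$.

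*The limit group.* The group $\Gamma=\bigcup_k\Gamma_k$ is discrete and free of infinite rank, by ping-pong. Its Poincaré series diverges at $1/4$. A weak limit of the Patterson–Sullivan measures of the $\Gamma_k$ is $\Gamma$-conformal of dimension at most $1/4$, so $\delta\le1/4$ by [Su1]. Thus $\delta=1/4$ and $\Gamma$ is of divergence type. Its Patterson–Sullivan measure $\mu$ is therefore unique and non-atomic [Ro].

All defining balls added after stage $k$ lie in $B_k$. Hence $\Lambda\subset\Lambda(\Gamma_k)\cup\Gamma_k\overline{B_k}$. The first set is $\mu$-null, because it consists of conical limit points of a group of exponent less than $1/4$. By (5.1),
$$\mu(F_k\overline{B_k})\ge1-1/k.$$

Given $\varphi$, apply Dirichlet's theorem to one value of $\varphi$ on each ball $\gamma B_k$, $\gamma\in F_k$. We get $\lambda_k\in[2\pi k,2\pi L_k]$ with $e^{i\lambda_k\varphi}=1+O_\varphi(1/k)$ on $F_k\overline{B_k}$. ∎

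## Appendix A. Proof of Proposition 4.2

Put $\tau=L^{-3d-4}/4$, and choose $q\in(1,2]$ with $(1-c\tau)L^{d(q-1)}\le1$. For a frequency cube $D$ of level $k$ with centre $\xi_D$, put
$$f_D(y)=\sum_{\xi_\gamma\in D}a_\gamma e^{i\langle\xi_\gamma,y\rangle}.$$
We construct functions $U_D\ge0$, constant on spatial cubes of level $k+1$, such that
$$|f_D|\le U_D,\qquad\big|\nabla\big(e^{-i\langle\xi_D,y\rangle}f_D\big)\big|\le L^kU_D.\tag{A.1}$$
For $k=k_0$, take $U_D=n_D$.

Let $k>k_0$, and fix a spatial cube $P\subset Q$ of level $k$. Write $f_j,\xi_j,U_j$ for the data of the $L^d$ frequency cubes of level $k-1$ in $D$. The $U_j$ are constant on $P$. Label them so that $U_1$ is largest, and put $U=\sum_jU_j$. We may assume $U>0$.

The gradient in (A.1) is at most $(L^k/2+L^{k-1})U\le\frac34L^kU$. So (A.1) holds for any $U_D\ge\max(|f_D|,\frac34U)$. We will arrange that
$$\int_PU_D^q\,d\nu\le C_P^{\,q-1}\,\nu(P)\sum_jU_j^q,\qquad C_P=\begin{cases}B,&P\text{ regular},\\ L^d,&\text{otherwise}.\end{cases}\tag{A.2}$$
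If $P$ is irregular, take $U_D=U$ and use Hölder's inequality. Suppose now that $P$ is regular. Call $j$ *far* if $|\xi_j-\xi_1|>8L^{k-1}/\varepsilon$. At most $B/6$ indices are not far.

*Case 1: $U_j\le L^{-2d}U_1$ for every far $j$.* The probability vector $p_j=U_j/U$ gives the far indices total mass at most $L^{-d}$. Its entropy is therefore at most
$$\log2+\log(B/6)+L^{-d}\log L^d\le\log B.$$
By Jensen's inequality, $\sum_jp_j^q\ge B^{1-q}$. So (A.2) holds with $U_D=U$.

*Case 2: some far index, say $2$, has $U_2>L^{-2d}U_1\ge L^{-3d}U$.* Put $\xi=\xi_1-\xi_2$ and $H=f_1\overline{f_2}/(U_1U_2)$. On $P$ we have $|H|\le1$, and $e^{-i\langle\xi,y\rangle}H$ is $2L^{k-1}$-Lipschitz.

Let $P',P''$ be the children given by (R2) for the direction of $\xi$. For $y'\in P'$ and $y''\in P''$, the number $\vartheta=|\langle\xi,y'-y''\rangle|$ satisfies
$$8L^{k-1}|y'-y''|\le\vartheta\le1.$$
If $|H-1|<L^{-2}$ at both points, then
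$$\vartheta/2\le|e^{i\vartheta}-1|<2L^{-2}+2L^{k-1}|y'-y''|\le4L^{k-1}|y'-y''|,$$
which is impossible. So $|H-1|\ge L^{-2}$ throughout one of the two children, say $P'$.

On $P'$ we have $\operatorname{Re}H\le1-L^{-4}/2$. Hence $|f_1+f_2|^2\le(U_1+U_2)^2-L^{-4}U_1U_2$, and so
$$|f_1+f_2|\le U_1+U_2-L^{-4}U_2/4.$$
Thus $|f_D|\le(1-\tau)U$ on $P'$. Take $U_D=(1-\tau)U$ on $P'$, and $U_D=U$ on the rest of $P$. Then
$$\int_PU_D^q\,d\nu\le(1-c\tau)U^q\nu(P)\le\nu(P)\sum_jU_j^q$$
by Hölder's inequality and the choice of $q$. This proves (A.2).

Finally, let $\iota_k(y)$ count the irregular cubes containing $y$ of levels $k_0+1,\dots,k$. This function is constant on cubes of level $k$, so (A.2) gives
$$\int_QU_D^q\,L^{-d(q-1)\iota_k}\,d\nu\le B^{q-1}\sum_j\int_QU_j^q\,L^{-d(q-1)\iota_{k-1}}\,d\nu .$$
Iterating from $k_1$ down to $k_0$ proves the proposition. ∎
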